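\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Convention}
\newtheorem*{standing}{Standing Hypothesis}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bd}{\partial}
\newcommand{\G}{\Gamma}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\St}{St}

\title{Recognizing products from the topology of a CAT(0) boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a group act geometrically on a proper CAT(0) space $X$. We prove that if the group preserves a decomposition of the visual boundary as a topological join, then a quasi-dense, closed convex subspace of $X$ is a metric product. Nothing is assumed about the Tits metric.

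It follows that the homeomorphism type of $\bd X$ often forces a splitting by itself. If $\bd X$ is homeomorphic to the boundary of a product of rank one spaces, none of which has a sphere-like boundary, then $X$ splits into factors with the same boundaries. This applies to joins of Menger curves and Sierpi\'nski carpets, and to the standard boundaries of centerless right-angled Artin groups.
\end{abstract}

\maketitle

\section{Introduction}

The boundary of a CAT(0) space carries a topology and a metric, and rigidity theorems usually start from the metric. Products are the basic example. The boundary of a product is a join in both senses. Conversely, if a group acts geometrically on $X$ and the Tits boundary is a spherical join, then $X$ \emph{splits}: some quasi-dense, closed convex subspace is a product of two unbounded spaces. Ricks \cite{ricks} showed that an invariant subset of circumradius at most $\frac\pi2$ is already enough.

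The topology holds less information. For instance, $\mathbb H^4$ is irreducible although its boundary is the join of two circles. Still, Ruane \cite{ruane} obtained a splitting when $\bd X$ is the suspension of a Cantor set. Chao \cite{chao} treated the join of two Cantor sets for groups containing $\mathbb Z^2$. Chao and Swenson \cite{chs} removed that assumption, and also treated the suspension of this join. In these cases the topology determines the Tits metric. For connected factors it need not: the Menger curve is the boundary of both hyperbolic and non-hyperbolic CAT(0) groups \cite{hhs}. One can nevertheless ask whether the product structure is determined. For a proper CAT(0) space $X$ with a geometric action, there are two versions of the problem.
\begin{enumerate}
\item If the group preserves a decomposition of $\bd X$ as a topological join, does $X$ split?
\item If $\bd X$ is only homeomorphic to the boundary of a product, and spheres are avoided, does $X$ split?
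\end{enumerate}
Both fall in the range of the Rank Rigidity Conjecture \cite{bb}, which has been established for cube complexes \cite{cs} and for spaces without $3$-flats \cite{stadler}. We answer the first question in general, and the second for products of rank one spaces. We assume no cell structure, no bound on the dimension of flats, no geodesic completeness, and no duality condition.

A \emph{simplex} of a topological join $A_0*\dots*A_k$ is the set of convex combinations of some points $a_i\in A_i$, at most one from each factor. We say $X$ \emph{splits off a line} if it splits with $\R$ as one of the two factors.

\begin{maintheorem}\label{equivariant}
Let $\G$ act geometrically on a proper \textnormal{CAT(0)} space $X$. Suppose $\bd X$ is a topological join $A_0*\dots*A_k$ of nonempty compacta, $k\ge1$, and that $\G$ permutes the simplices. Then $X$ splits. More precisely, either $X$ splits off a line, or it has a quasi-dense, closed convex subspace $X_0\times\dots\times X_k$ with $\bd X_i=A_i$.
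\end{maintheorem}

Call a compactum \emph{sphere-like} if each map from it to a compact polyhedron is null-homotopic on every proper closed subset. Spheres are sphere-like. An $m$-dimensional compactum that properly contains an $m$-sphere is not, because it retracts onto that sphere \cite[Chapter VI]{hw}. By a \emph{rank one space} we mean a proper CAT(0) space with a geometric action that contains a rank one isometry.

\begin{maintheorem}\label{topological}
Let $Y_0,\dots,Y_k$, $k\ge1$, be rank one spaces whose boundaries are not sphere-like. Let $X$ be any proper \textnormal{CAT(0)} space with a geometric action, and let $h\colon\bd X\to\bd(Y_0\times\dots\times Y_k)$ be a homeomorphism. Then $X$ has a quasi-dense, closed convex subspace $X_0\times\dots\times X_k$ with $h(\bd X_i)=\bd Y_i$.
\end{maintheorem}

No relation between the groups is assumed. If $X$ is geodesically complete, then the convex subspace is $X$ itself.

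\begin{maincorollary}\label{examples}
Let $X$ be a proper \textnormal{CAT(0)} space with a geometric action. Then $X$ has a quasi-dense, closed convex subspace that is a product of $k+1$ unbounded factors if $\bd X$ is homeomorphic to either
\begin{enumerate}
\item a join of $k+1$ spaces, each a Menger curve or a Sierpi\'nski carpet; or
\item the boundary of the universal cover of the Salvetti complex of a centerless right-angled Artin group with $k+1$ irreducible direct factors.
\end{enumerate}
\end{maincorollary}

The method also tolerates one spherical factor of low dimension.

\begin{maintheorem}\label{circle}
Let $\G$ act geometrically on a proper \textnormal{CAT(0)} space $X$. Then $X$ splits in each of the following cases.
\begin{enumerate}
\item Some proper $\G$-invariant subset of $\bd X$ is homeomorphic to a circle.
\item $\bd X$ is homeomorphic to $S*\bd Y_0*\dots*\bd Y_k$, where $k\ge0$, $S$ is $S^0$ or $S^1$, and the $Y_i$ are rank one spaces whose boundaries are not sphere-like.
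\end{enumerate}
\end{maintheorem}

We do not know whether part (2) holds for spheres of dimension two or more.

The strategy is the one behind the Centers Lemma of \cite{ricks}. One folds $\bd X$ onto a top-dimensional round sphere $K$, using the limit operators of Guralnik and Swenson \cite{gs}, and studies an invariant set through its trace on $K$. We choose $K$ so that the foldings are retractions and compute the distance from every point of $\bd X$ to every point of $K$. This shows that the edges of an invariant join are continuous in the Tits metric, and then that the trace of each factor is orthogonal to the directions in which the other factors leave $K$. The idea of following the edges of a join under limit operators, and collapsing two of them by pulling, is due to Chao and Swenson \cite{chs}.

\section{Radius and Splittings}

\begin{standing}
Throughout, $\G$ acts geometrically on a proper CAT(0) space $X$, and $\bd X$ has at least three points. Invariant means $\G$-invariant.
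\end{standing}

\begin{convention}
Topological terms applied to $\bd X$ refer to the cone topology, and $d$ is the angle metric, which takes values in $[0,\pi]$.
\end{convention}

We use the following facts from \cite{bh}. The metric $d$ is lower semicontinuous. Its topology is at least as fine as the cone topology, so the two agree on $d$-compact sets. Points at distance less than $\pi$ are joined by a unique geodesic. Points at distance $\pi$ are called \emph{antipodes}.

\begin{theorem}[Ricks \cite{ricks}]\label{radius}
Let $G$ act cocompactly by isometries on a proper \textnormal{CAT(0)} space $Y$. Suppose some nonempty $G$-invariant subset of $\bd Y$ lies in a closed ball of radius $\frac\pi2$. If $G$ fixes no point of $\bd Y$, or if the action is geometric and $|\bd Y|\ge3$, then $Y$ splits.
\end{theorem}

The next statement rests on work of Papasoglu and Swenson \cite{ps}; see the last section of \cite{ricks}.

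\begin{proposition}\label{line}
If a finite index subgroup of $\G$ fixes a point of $\bd X$, or if $(\bd X,d)$ is a spherical suspension, then $X$ splits off a line.
\end{proposition}

\begin{corollary}\label{derham}
Suppose $X$ does not split off a line. Then there are a quasi-dense, closed convex subspace $W_1\times\dots\times W_s$ with unbounded factors, and a finite index subgroup $\G_0$ preserving this subspace and each factor, such that for every $l$:
\begin{enumerate}
\item no nonempty $\G_0$-invariant subset of $\bd W_l$ lies within distance $\frac\pi2$ of a single point of $\bd W_l$;
\item $\bd W_l$ is not isometric to a unit sphere.
\end{enumerate}
\end{corollary}

\begin{proof}
Take a minimal nonempty invariant closed convex subspace $X'$. By Caprace and Monod \cite[Proposition 1.5 and Theorem 5.1]{cm} (see also \cite{fl}), $X'$ has no proper closed convex subset with the same boundary, and it is canonically a product of a Euclidean space and irreducible spaces $W_1,\dots,W_s$. The Euclidean factor is trivial by hypothesis. Let $\G_0$ consist of the elements that preserve each $W_l$. It acts cocompactly on $W_l$, and by Proposition \ref{line} it fixes no point of $\bd W_l$. The only quasi-dense, closed convex subset of $W_l$ is $W_l$ itself, so (1) follows from Theorem \ref{radius}. Part (2) follows from Proposition \ref{line}.
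\end{proof}

\section{Limiting Operations}

\subsection{Limit operators}

Let $\E$ be the closure of $\G$ in the compact space of all maps $\bd X\to\bd X$, with the topology of pointwise convergence. Its elements are the \emph{operators} of \cite{gs}. Every sequence in $\G$ has a limit in $\E$ along a nonprincipal ultrafilter. The set $\E$ is closed under composition. Operators are $1$-Lipschitz for $d$, and they map each closed invariant subset of $(\bd X)^m$ into itself.

\begin{theorem}[$\pi$-convergence {\cite[Lemma 19]{ps}}, {\cite[Theorem 3.3]{gs}}]\label{pi}
Let $o\in X$. Suppose that along an ultrafilter $\gamma_i\to T\in\E$, $\gamma_io\to p\in\bd X$, and $\gamma_i^{-1}o\to q\in\bd X$. Then $d(z,q)+d(Tz,p)\le\pi$ for all $z\in\bd X$.
\end{theorem}

\subsection{Pulling}

Let $c$ be a geodesic ray ending at $q$. Choose $\gamma_i\in\G$ so that the points $\gamma_ic(i)$ are bounded. Along an ultrafilter, let $T=\lim\gamma_i$ and $p=\lim\gamma_ic(0)$. Following \cite{gs}, we say $T$ \emph{pulls from $q$ toward $p$}.

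\begin{lemma}[\cite{gs}]\label{pull}
If $T$ pulls from $q$ toward $p$, then for all $z\in\bd X$,
\[d(Tz,Tq)=d(z,q)\qquad\text{and}\qquad d(Tz,p)=\pi-d(z,q).\]
\end{lemma}

\begin{proof}
The rays $t\mapsto\gamma_ic(i+t)$ converge to a line from $p$ to $Tq$, so $d(p,Tq)=\pi$. We have $d(Tz,Tq)\le d(z,q)$, and $d(Tz,p)\le\pi-d(z,q)$ by Theorem \ref{pi}. The triangle inequality forces equality in both.
\end{proof}

\subsection{Retractions}

Let $n-1$ be the geometric dimension of the Tits boundary. By Kleiner \cite[Theorem C]{kleiner}, $n$ is finite and $X$ contains an $n$-flat. By Balser and Lytchak \cite[Lemma 3.1]{bl}, the boundary of such a flat contains an antipode of every point of $\bd X$.

If $K$ is the boundary of an $n$-flat, we identify it with the unit sphere of $\R^n$. A \emph{retraction} is an operator that maps $\bd X$ into $K$ and fixes $K$ pointwise.

\begin{proposition}\label{sphere}
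There is an $n$-flat whose boundary $K$ has the following properties.
\begin{enumerate}
\item For each $w\in K$ there is a retraction $\rho_w$ with $d(\rho_wz,w)=d(z,w)$ for all $z\in\bd X$.
\item Every point of $\bd X$ has the form $Tx$ with $T\in\E$ and $x\in K$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $\G\times\R^n$ acts on the space of isometric embeddings $\R^n\to X$, with the topology of locally uniform convergence. One compact set meets every orbit, so there is a minimal nonempty closed invariant subset $\M$. Fix $f\in\M$, and let $K$ be the image of the boundary map $\bd f$.

Let $w\in K$, and let $T=\lim\gamma_i$ pull from $w$ along the ray $t\mapsto f(tw)$. The embeddings $\gamma_if(\,\cdot+iw)$ converge to some $f'\in\M$. Thus $T\circ\bd f=\bd f'$, and $T$ pulls toward $\bd f'(-w)$. By minimality $f$ is a limit of translates of $f'$, so some $T'\in\E$ satisfies $T'\circ\bd f'=\bd f$. The operator $P_w=T'T$ fixes $K$ pointwise. By Lemma \ref{pull},
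\[d(P_wz,w)\le d(z,w),\qquad d(P_wz,-w)\le\pi-d(z,w).\]
Both are equalities, since $d(w,-w)=\pi$. For the same reason, they remain equalities if we follow $P_w$ by any operator fixing $K$ pointwise.

Extend $w=w_1$ to an orthonormal basis $w_1,\dots,w_n$, and put $\rho_w=P_{w_n}\cdots P_{w_1}$. For $z'=\rho_wz$ we get $d(z',w)=d(z,w)$, and $d(z',w_j)+d(z',-w_j)=\pi$ for all $j$. It remains to see that $z'\in K$. Let $b$ be a Busemann function of $z'$ and set
\[u(v)=\lim_{t\to\infty}b(f(tv))/t,\qquad v\in\R^n.\]
This function is convex and positively homogeneous, and $u(v)=-\cos d(z',v)$ for unit $v$ (see \cite[\S3]{klm}). As $u(-w_j)=-u(w_j)$, subadditivity gives $u\le\ell$ for the linear function $\ell$ that agrees with $u$ on the basis. Then $u(v)\ge-u(-v)\ge\ell(v)$, so $u$ is linear. On $K$ we have $u\le1$, with equality at an antipode $x\in K$ of $z'$. Hence $u(-x)=-1$, that is, $z'=-x\in K$. This proves (1).

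Part (2) is the density argument of \cite{bms}. Given $z$, choose $\gamma_i$ with $\gamma_io\to z$, and let $T=\lim\gamma_i$ and $q=\lim\gamma_i^{-1}o$. If $x\in K$ is an antipode of $q$, then $Tx=z$ by Theorem \ref{pi}.
\end{proof}

From now on, $K$ and the $\rho_w$ are as in Proposition \ref{sphere}.

\begin{definition}
For $z\in\bd X$, let $R(z)\subseteq K$ be the set of images of $z$ under all retractions.
\end{definition}

\begin{corollary}\label{shadow}
Let $z\in\bd X$ and $w\in K$.
\begin{enumerate}
\item $d(z,w)=\max_{y\in R(z)}d(y,w)$, and the maximum is attained at $\rho_wz$.
\item If $z\notin K$, then $R(z)$ has at least two points.
\item If $x\in R(z)$, then $\rho_{-x}z=x$.
\item If $A$ is closed and invariant, and $A\cap K$ lies within $\frac\pi2$ of $w$, then so does $A$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) holds because retractions are $1$-Lipschitz and fix $w$. If $R(z)=\{y\}$, then (1) gives $d(z,y)=0$; this proves (2). For (3), take $w=-x$ in (1). For (4), note that $\rho_w(A)\subseteq A\cap K$.
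\end{proof}

Part (4) is the form of the Centers Lemma of \cite{ricks} that we will need.

\begin{lemma}\label{subsphere}
Let $L$ be a great subsphere of $K$, possibly $K$ itself. If some invariant subset of $L$ lies in no closed hemisphere of $L$, then $L$ is invariant.
\end{lemma}

\begin{proof}
For $\gamma\in\G$, the set $L\cap\gamma L$ contains the given subset, and it contains the geodesic between any two of its non-antipodal points. So the cone over it is a convex cone in the span of $L$ that lies in no closed half-space. Such a cone is the whole span. Thus $L\subseteq\gamma L$ for every $\gamma$.
\end{proof}

\section{Edges Lemma}

We first show that a point with only two images under retraction can be used to identify those images.

\begin{lemma}\label{tripod}
Suppose $R(z)$ consists of two distinct points $z_1,z_2$. Then some $T\in\E$ satisfies $Tz_1=Tz_2\ne Tz$. Given $x\in K\smallsetminus\{z_1,z_2\}$, we can also arrange that $Tx\ne Tz_1$.
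\end{lemma}

\begin{proof}
If $n=1$, then $z$ is antipodal to both points of $K$, and we pull from $z$. So let $n\ge2$. Let $s\in K$ be a midpoint of $z_1$ and $z_2$, and put $\phi=d(s,z_i)\in(0,\frac\pi2]$. By Corollary \ref{shadow}(1), $d(z,s)=\phi$. Hence each retraction maps the geodesic from $s$ to $z$ isometrically onto the geodesic from $s$ to $z_1$ or to $z_2$. For $0<t\le\phi$, let $z^t,z_1^t,z_2^t$ be the points at distance $t$ from $s$ on these three geodesics. Then $R(z^t)=\{z_1^t,z_2^t\}$, and so
\[d(z^t,s)=t,\qquad d(z^t,z_i)=\phi+t,\qquad d(z^t,z)=\phi-t.\]

Let $T$ pull from $z^t$ toward a point $p$. By Lemma \ref{pull}, $d(Ts,p)=\pi-t$ and $d(Tz_i,p)=\pi-t-\phi$. Also $d(Ts,Tz_i)\le\phi$. Therefore $Tz_1$ and $Tz_2$ both equal the point at distance $\phi$ from $Ts$ on the unique geodesic from $Ts$ to $p$. Since $T$ preserves distances from $z^t$, this point is not $Tz$.

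Suppose $Tx=Tz_1$ for every choice of $t$. Then $\max_id(z_i^t,x)=d(z^t,x)=\phi+t$ for all $t$. Letting $t\to0$ gives $d(s,x)=\phi$. Taking $t=\phi/2$ then shows that $s$ lies on the geodesic in $K$ from some $z_i^t$ to $x$. Hence $x\in\{z_1,z_2\}$.
\end{proof}

For the rest of this section, assume $\bd X=A_0*\dots*A_k$ as in Theorem \ref{equivariant}, and that each $A_i$ is invariant. For vertices $a,b$ in different factors, $[a,b]$ denotes the edge of the topological join between them. It is not assumed to be a geodesic.

The condition that a point lie in the simplex with given vertices is closed and invariant. So is the condition that two points occur in a given weak order along a given edge. Therefore:
\begin{itemize}
\item[$(*)$] An operator $T$ maps the simplex with vertices $a_i$ into the simplex with vertices $Ta_i$, and it is weakly monotone on each edge.
\end{itemize}

\begin{lemma}\label{carrier}
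If $x\in K$ lies in the interior of a simplex, then all vertices of that simplex lie in $K$. Thus $K\subseteq(A_0\cap K)*\dots*(A_k\cap K)$.
\end{lemma}

\begin{proof}
A retraction fixes $x$, so by $(*)$ it fixes each of these vertices.
\end{proof}

\begin{lemma}[Edges Lemma]\label{edges}
An edge with both endpoints in $K$ lies in $K$. Every edge $[a,b]$ is $d$-compact, and every operator $T$ maps it onto $[Ta,Tb]$.
\end{lemma}

\begin{proof}
Let $e$ be an edge with endpoints in $K$, and suppose $z\in e\smallsetminus K$. Let $z_1,z_2\in K$ be the endpoints of the component of $e\smallsetminus K$ that contains $z$. By $(*)$, a retraction sends $z$ to a point of $e\cap K$ weakly between $z_1$ and $z_2$. So $R(z)=\{z_1,z_2\}$ by Corollary \ref{shadow}(2). Lemma \ref{tripod} now gives an operator that is not weakly monotone on $e$, contrary to $(*)$. Hence $e\subseteq K$.

Now let $[a,b]$ be any edge. Write one of its interior points as $T_0x$, with $T_0\in\E$ and $x\in K$. By $(*)$, the simplex containing $x$ in its interior has vertices $a',b'$ with $T_0a'=a$ and $T_0b'=b$. These lie in $K$ by Lemma \ref{carrier}, so $[a',b']\subseteq K$ is $d$-compact and $d$-connected. Its image under the $1$-Lipschitz map $T_0$ is a connected subset of the arc $[a,b]$ containing both ends. The image is therefore $[a,b]$, which is $d$-compact.

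The two topologies thus agree on $[a,b]$. So every operator is continuous on $[a,b]$, and the last claim follows from $(*)$.
\end{proof}

\begin{proposition}\label{orthogonal}
Let $a\in A_i\cap K$ and $b\in A_j$, with $i\ne j$. Then $d(b,a)+d(b,-a)=\pi$.
\end{proposition}

\begin{proof}
Let $y=\rho b$ for a retraction $\rho$, and let $x\ne a$ be a point of $[a,y]\subseteq K$. By Lemma \ref{edges}, $x=\rho z$ for some $z\in[a,b]$. By Corollary \ref{shadow}(3), also $x=\rho_{-x}z$, so $x\in[a,\rho_{-x}b]$. Distinct edges from $a$ to $A_j$ meet only in $a$. Hence $\rho_{-x}b=y$, and so
\[d(b,-x)=d(y,-x).\]
Letting $x\to a$ along $[a,y]$ gives $d(b,-a)=d(y,-a)$. This holds for every $y\in R(b)$. For $y=\rho_ab$ we obtain $d(b,-a)=\pi-d(y,a)=\pi-d(b,a)$.
\end{proof}

\section{Proof of Theorem \ref{equivariant}}

Two vertices are joined by an edge exactly when they lie in different factors, so $\G$ permutes the $A_i$. Assume $X$ does not split off a line. Pass to a finite index subgroup preserving each $A_i$, apply Corollary \ref{derham}, and rename the resulting subgroup $\G$. Choose $K$ for this group.

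Put $Z_l=\bd W_l$. Each $z\in\bd X$ has weights $|z|_l\ge0$ with $\sum_l|z|_l^2=1$, and a component $z_l\in Z_l$ whenever $|z|_l>0$. They satisfy
\begin{equation}\label{cosine}
\cos d(z,z')=\sum_l|z|_l\,|z'|_l\cos d(z_l,z'_l).
\end{equation}
Weights are continuous and invariant, and components are continuous and equivariant. So operators preserve weights and commute with taking components. Applying this to a retraction shows that each $K_l=K\cap Z_l$ is nonempty, and that the components of a point $x\in K$ lie in $K$. By \eqref{cosine} these components are orthonormal, and $x=\sum|x|_lx_l$. Hence the $K_l$ are the unit spheres of mutually orthogonal subspaces that span $\R^n$.

\smallskip\noindent\emph{Step 1. Let $B\subseteq Z_l$ be nonempty, closed and invariant. Then $B\cap K$ lies in no closed hemisphere of $K_l$, and $B\not\subseteq K$.}

The first claim follows from Corollaries \ref{shadow}(4) and \ref{derham}(1). If $B\subseteq K$, then $K_l$ is invariant by Lemma \ref{subsphere}. Each point of $Z_l$ is $Tx$ for some $T\in\E$ and $x\in K$, and $x\in K_l$ because $T$ preserves weights. So $Z_l=K_l$, contradicting Corollary \ref{derham}(2).

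\smallskip
Say $A_i$ \emph{involves} $l$ if $|a|_l>0$ for some $a\in A_i$.

\smallskip\noindent\emph{Step 2. No $l$ is involved in two different factors.}

Suppose $A_i$ and $A_j$ both involve $l$, with $i\ne j$. For small $\epsilon>0$, the set
\[B_i=\{a_l\mid a\in A_i,\ |a|_l\ge\epsilon\}\]
is nonempty, closed and invariant, and so is the analogous set $B_j$. By Step 1 there is $b\in A_j$ with $|b|_l\ge\epsilon$ and $b_l\notin K$. Choose distinct points $y,y'\in R(b_l)\subseteq K_l$.

Applying a retraction, we see that every point of $B_i\cap K$ is $a_l$ for some $a\in A_i\cap K$ with $|a|_l\ge\epsilon$. By Proposition \ref{orthogonal} and \eqref-free use of formula (\ref{cosine}),
\[0=\sum_m|a|_m|b|_m\bigl(\cos d(b_m,a_m)+\cos d(b_m,-a_m)\bigr).\]
No term is positive, because $d(b_m,a_m)+d(b_m,-a_m)\ge\pi$. So the term $m=l$ vanishes, which means $d(b_l,a_l)=\pi-d(b_l,-a_l)$. By Corollary \ref{shadow}(1), the two sides are the largest and the smallest distance from $a_l$ to a point of $R(b_l)$. Hence $a_l$ is equidistant from $y$ and $y'$. Thus $B_i\cap K$ is orthogonal to $y-y'$, which contradicts Step 1.

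\smallskip
Let $X_i$ be the product of those $W_l$ for which $A_i$ involves $l$. Then $A_i\subseteq\bd X_i$. Let $L_i=K\cap\bd X_i$, a sphere of dimension $n_i-1$. Step 2 gives $\sum n_i\le n$.

\smallskip\noindent\emph{Step 3. Every $W_l$ occurs in some $X_i$, and $A_i=\bd X_i$.}

By Lemma \ref{carrier}, the $(n-1)$-sphere $K$ embeds in $(A_0\cap K)*\dots*(A_k\cap K)$. This space embeds in the abstract join $L_0*\dots*L_k$, a sphere of dimension $\sum n_i-1$. An $(n-1)$-sphere embeds neither in a sphere of lower dimension nor in a proper subset of an $(n-1)$-sphere. So $\sum n_i=n$, and $A_i\cap K=L_i$ for every $i$. The first equality says that every $W_l$ occurs. Finally, each $z\in\bd X_i$ is $Tx$ for some $T\in\E$ and $x\in K$. Comparing weights gives $x\in L_i\subseteq A_i$, and so $z\in A_i$.\qed

\section{Homeomorphisms of Joins}

To deduce Theorem \ref{topological}, we show that the simplices of a join are often determined by its topology. The mechanism is that homotopies cannot move the points of the factors. It is familiar from the study of products of Menger curves \cite{kkt}.

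\begin{definition}
A compactum $A$ is \emph{stiff} if it has no isolated points and, for each open $U\subseteq A$, every homotopy $U\times[0,1]\to A$ that starts at the inclusion is stationary.
\end{definition}

\begin{lemma}\label{stiff}
If $Y$ is a rank one space and $A=\bd Y$ is not sphere-like, then $A$ is stiff.
\end{lemma}

\begin{proof}
The space $A$ has at least three points. The group fixes none of them, by Proposition \ref{line} and the presence of a rank one isometry. So $A$ has no isolated points, and the pairs $(g^+,g^-)$ of fixed points of rank one elements are dense in $A\times A$ \cite[Theorem 1.1]{ham}. Each such $g$ acts with north--south dynamics \cite[Lemma III.3.3]{ballmann}.

Choose a proper closed subset $P$ and a map $f$ from $A$ to a compact polyhedron that is not null-homotopic on $P$. If $A$ is not stiff, then some nonempty open set $U$ can be homotoped into $A\smallsetminus U$. Take $g$ with $g^+\in U$ and $g^-\notin P$. After a homotopy, $f$ is constant on a neighborhood $N$ of $g^-$. For large $m$, both $g^mP$ and $g^m(A\smallsetminus N)$ lie in $U$. Then $f\circ g^{-m}$ is constant outside $U$, so it is null-homotopic on $g^mP$. This contradicts the choice of $f$.
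\end{proof}

\begin{proposition}\label{homeos}
Let $A_0,\dots,A_k$ be nonempty stiff compacta.
\begin{enumerate}
\item If $k\ge1$, then every homeomorphism of $A_0*\dots*A_k$ permutes the simplices, and this space is not a topological suspension.
\item If $k\ge0$ and $S$ is a sphere, then every homeomorphism of $S*A_0*\dots*A_k$ preserves $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $Z=S*A_0*\dots*A_k$, with $S=\varnothing$ in case (1). Let $D=S*\Delta^k$, a closed ball. Then $Z$ is a quotient of $A_0\times\dots\times A_k\times D$, with identifications only over $\bd D$. A \emph{cell} is the image of some $\{(a_0,\dots,a_k)\}\times D$, and the corresponding \emph{open cell} is the image of the interior. Let $O_i\subseteq Z$ be the open set where the weight of $A_i$ is positive, and let $\pi_i\colon O_i\to A_i$ be the projection.

First let $h_t$ be a continuous family of homeomorphisms of $Z$, and let $z\in Z$. We claim that
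\begin{itemize}
\item[$(**)$] the function $t\mapsto\pi_i(h_tz)$ is locally constant where it is defined.
\end{itemize}
Indeed, suppose $h_{t_0}z\in O_i$, and let $\sigma$ be a continuous section of $\pi_i$ through this point. The maps $\pi_ih_th_{t_0}^{-1}\sigma$ are defined near $\pi_i(h_{t_0}z)$ for $t$ near $t_0$, and they equal the inclusion at $t_0$. Stiffness gives the claim.

Now fix a homeomorphism $h$. An isotopy of $D$ supported in its interior induces an isotopy $\psi_t$ of $Z$. Applying $(**)$ to the families $h\psi_t$ shows that $\pi_j\circ h$ is locally constant on each open cell, wherever it is defined.

Let $\St(z)$ be the union of the cells containing $z$. Near $z$, it is the set of points $z'$ with $\pi_i(z')=\pi_i(z)$ for all $i$ such that $z\in O_i$. The point $z$ has arbitrarily small neighborhoods $N$ such that, for every cell containing $z$, the intersection of $N$ with the open cell is connected and is dense in the intersection of $N$ with the cell. Suppose $hz\in O_j$, and take $N$ so small that $hN\subseteq O_j$. Then $\pi_j\circ h$ is constant on $N\cap\St(z)$. So $h$ maps the germ of $\St(z)$ at $z$ into the germ of $\St(hz)$ at $hz$. Applying the same argument to $h^{-1}$ shows that it is onto.

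Since the $A_i$ have no isolated points, $S$ is the set of points $z$ for which $\St(z)$ is a neighborhood of $z$. This proves (2).

In case (1), $\St(z)$ is a $k$-manifold near $z$ if $z$ lies in an open cell. Otherwise every neighborhood of $z$ in $\St(z)$ contains three $k$-dimensional half-balls glued along a common face, so $\St(z)$ is not a $k$-manifold there. Hence $h$ preserves the union of the open cells. All the $\pi_j\circ h$ and $\pi_j\circ h^{-1}$ are constant on each open cell, so $h$ permutes the cells. The simplices are exactly the nonempty intersections of cells, so $h$ permutes them too.

Finally, an isotopy starting at the identity sends vertices to vertices, and so it fixes every vertex by $(**)$. There are infinitely many vertices, whereas in a suspension every point other than the two poles is moved by some isotopy.
\end{proof}

\section{Conclusion}

We can now assemble the remaining results of the introduction.

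\begin{proof}[Proof of Theorem \ref{topological}]
The boundary of $Y_0\times\dots\times Y_k$ is the topological join of the $\bd Y_i$, which are stiff by Lemma \ref{stiff}. Transport this join structure to $\bd X$ by $h^{-1}$. By Proposition \ref{homeos}(1), the group acting on $X$ permutes the simplices, and $\bd X$ is not a suspension. In particular, $X$ does not split off a line. Theorem \ref{equivariant} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
The Menger curve and the Sierpi\'nski carpet are boundaries of rank one spaces, for example of right-angled Fuchsian buildings and of convex hulls of Kleinian groups, respectively. Each is one-dimensional and properly contains a circle, so neither is sphere-like.

In (2), each direct factor is irreducible and not cyclic. The universal cover $Y$ of its Salvetti complex is therefore a rank one space \cite{cs} with infinite boundary. Let $m=\dim Y$. Then $\bd Y$ is an inverse limit of metric spheres, each of dimension at most $m-1$, so $\dim\bd Y\le m-1$. It properly contains the boundary sphere of an $m$-flat, and so it is not sphere-like. In both cases Theorem \ref{topological} applies when $k\ge1$, and there is nothing to prove when $k=0$.
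\end{proof}

\begin{proof}[Proof of Theorem \ref{circle}]
(1) Let $S\ne\bd X$ be an invariant circle. If $S\cap K$ lies in a closed hemisphere of $K$, then $X$ splits by Corollary \ref{shadow}(4) and Theorem \ref{radius}. So assume it does not. By Proposition \ref{sphere}(2), $K\not\subseteq S$. Hence $n\ge2$, and $S\cap K$ has at least three points.

Suppose $z\in S\smallsetminus K$. Let $z_1,z_2$ be the endpoints of its component in $S\smallsetminus K$, and let $x$ be a third point of $S\cap K$. For every $\gamma\in\G$, the pair $\gamma z_1,\gamma z_2$ separates $\gamma z$ from $\gamma x$ in $S$. Passing to the limit has two consequences. First, a retraction sends $z$ into the closure of its component, so $R(z)=\{z_1,z_2\}$. Second, an operator $T$ with $Tz_1=Tz_2$ must send $z$ or $x$ to that same point. Together these contradict Lemma \ref{tripod}.

Thus $S\subseteq K$. By Lemma \ref{subsphere}, $K$ is invariant, and by Proposition \ref{sphere}(2), $\bd X=K$. So $X$ splits by Proposition \ref{line}.

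(2) By Lemma \ref{stiff} and Proposition \ref{homeos}(2), the sphere $S$ is invariant. If it is a circle, apply (1). If it has two points, apply Proposition \ref{line}.
\end{proof}

The proofs use the linear order of an edge, or the cyclic order of a circle, in an essential way. In a join with a sphere of higher dimension, homeomorphisms preserve discs but not edges. We have found no substitute for the Edges Lemma in that case.

\end{document}
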